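\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\End}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
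\DeclareMathOperator{\Quot}{Quot}

\begin{document}

\title{Moduli of sheaves on surfaces, uniformly in the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using commutators of twisted endomorphisms and an induction on the rank, we prove that the moduli space of semistable sheaves on a polarized complex surface is irreducible, normal and of the expected dimension as soon as the normalized discriminant exceeds a constant that does not depend on the rank. In the theorem of Gieseker--Li and O'Grady it is therefore enough that the second Chern class grow linearly with the rank, and this order of growth is optimal.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The \emph{discriminant} of a torsion-free sheaf $E$ of rank $r$ on a smooth projective surface $X$ is
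$$\Delta=\frac1r\Big(c_2-\frac{r-1}{2r}\,c_1^2\Big).$$
With this normalization it does not change if $E$ is twisted by a line bundle or replaced by $E^{\oplus m}$. Fix a polarization $H$, and let $M(r,\Lambda,c_2)$ be the moduli space of Gieseker semistable sheaves with rank $r$, determinant $\Lambda$ and second Chern class $c_2$. For small $\Delta$ this space can have excess dimension \cite{OG1} or many connected components \cite{CHK}. We are interested in how large $\Delta$ must be for such phenomena to disappear.

In rank two, Donaldson \cite{Do} and Zuo \cite{Zu} proved that the moduli space is generically smooth for $\Delta\gg0$, and Gieseker and Li \cite{GL1} proved that it is irreducible. Gieseker--Li \cite{GL2} and O'Grady \cite{OG1} extended the theory to every rank. O'Grady's bound for generic smoothness is effective, and Langer \cite{La2} obtained further effective results. In all of these theorems the lower bound on $\Delta$ depends on $r$; see also \cite[Theorem 3.14]{Hu}. Bounds free of $r$ are known on special surfaces, such as $\PP^2$ \cite{DL}, ruled surfaces \cite{Wa}, and K3 or abelian surfaces \cite{KLS}, where the canonical class makes the obstructions easy to control.

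In \cite[Section 1]{OG2} O'Grady asked for sharp bounds. For a minimal surface of general type, polarized close to the canonical class, he asked whether the moduli space is reduced of the expected dimension whenever $c_2-\frac{r-1}{2r}c_1^2>r(p_g+1)$, that is, whenever $\Delta>p_g+1$. We prove that a bound of this shape, independent of the rank, exists on every polarized surface, and that it also gives irreducibility. We do not obtain the particular constant $p_g+1$.

The difficulty comes from two different scales. The error terms in the usual dimension counts have order at least $r^2$. On the other hand, sheaves with a rank one subsheaf of nearly the same slope have expected codimension of order $r\Delta$ only. When $r$ is much larger than $\Delta$, such sheaves cannot be avoided by a dimension argument.

We treat the two scales separately. Sheaves that break into pieces of comparable slopes are counted by induction on the rank. For the remaining ones, a single non-scalar map $E\to E\otimes K_X$ yields a twisted endomorphism with small centralizer. In a large family, taking commutators with it produces more sections of twists of $\End E$ than Riemann--Roch and a vanishing estimate allow. It follows that the moduli space is a local complete intersection, smooth in codimension one, and irreducibility becomes a question of connectedness. Our main result is:

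\vskip.05in
\textbf{Theorem \ref{main}.} \emph{Let $(X,H)$ be a smooth complex polarized surface. There is a constant $\Delta_X$, depending only on $(X,H)$, such that for every $r\ge2$, every $\Lambda$, and every $c_2$ with $\Delta\ge\Delta_X$, the space $M(r,\Lambda,c_2)$ is non-empty, irreducible and normal, of dimension $2r^2\Delta-(r^2-1)\chi(\OO_X)$. The $\mu$-stable vector bundles with $H^2(\End_0E)=0$ form a dense open subset of it.}
\vskip.05in

For $c_1=0$ the hypothesis reads $c_2\ge \Delta_X\, r$. When $\chi(\OO_X)>0$ no sublinear bound can work, because the expected dimension is negative for $c_2<\frac38\chi(\OO_X)\,r$.

Several ingredients come from earlier work. That a twisted endomorphism commutes with the tangent directions along which it deforms is the starting point of \cite{Do}. Our count of filtered sheaves is in the manner of \cite{DL}. The elementary modifications of Lemma \ref{boundary} are O'Grady's, and the comparison of components through double duals goes back to \cite{GL1}. For boundedly many ranks we use the theorems of \cite{GL2} and \cite{OG1} themselves.

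\vskip.1in

Section 2 fixes the notation and collects estimates for sections and for numbers of moduli. In section 3 we state the key lemma and deduce from it generic smoothness and then irreducibility. The key lemma is proved in section 4. Section 5 contains two consequences and some open questions.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Moduli of sheaves of bounded width}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Notation}

The base field is $\C$, and $X$ is connected. Replacing $H$ by a multiple, we assume that $H=\OO(1)$ is very ample. We put $d=H^2$ and write $K$ for the canonical bundle. We fix $j_0\ge0$ such that $K^{-1}(j_0)$ is globally generated, and a finite morphism $f:X\to\PP^2$ with $f^*\OO(1)=H$. A subscript $0$ on $\Hom$, $\Ext$ or $\End$ denotes the traceless part, and $x_+=\max(x,0)$.

The letter $C$, and the constants implied by $O(\cdot)$, may change from line to line. They depend only on $(X,H)$ and on parameters declared fixed, and \emph{never on the rank or the Chern classes}.

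For $E$ torsion-free of rank $r$, set $\nu=c_1/r\in\NS(X)_\R$ and $\mu=\nu\cdot H$. The \emph{slopes} of $E$ are those of its Harder--Narasimhan factors, and its \emph{width} is $\mu_{\max}-\mu_{\min}$. With $P(\xi)=\frac12\xi\cdot(\xi-K)+\chi(\OO_X)$, the Riemann--Roch formula is
\begin{equation}\label{RR}
\chi(E,E')=rr'\big(P(\nu'-\nu)-\Delta-\Delta'\big).
\end{equation}
If $E$ is filtered with torsion-free factors of invariants $r_i,\nu_i,\Delta_i$, then
\begin{equation}\label{additive}
r\Delta=\sum_i r_i\Delta_i-\frac1{2r}\sum_{l<i}r_ir_l(\nu_i-\nu_l)^2 .
\end{equation}
By the Hodge index theorem $\|\xi\|^2:=(\xi\cdot H)^2/d-\xi^2$ is non-negative, and
\begin{equation}\label{hodge}
P(\xi)\le C\big(1+(\xi\cdot H)^2\big)-\tfrac14\|\xi\|^2 .
\end{equation}

A \emph{type} is a triple $v=(r,c_1,c_2)$ with $r\geq1$ and $c_1\in\NS(X)$. Fix a compact set $\Pi=-\Pi$ whose translates by $\NS(X)$ cover $\NS(X)_\R$. We call $v$ \emph{normalized} if $\nu\in\Pi$. This can always be arranged by a twist. For $E$ of normalized type and $k\ge0$,
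\begin{equation}\label{hilb}
\chi(E(k))=r\big(\tfrac d2k^2-\Delta\big)+O\big(r(k+1)\big).
\end{equation}

We use the following standard facts from \cite{HL}. A $\mu$-semistable sheaf has $\Delta\ge0$ (Bogomolov). Tensor products and finite pull-backs preserve $\mu$-semistability. Sheaves of a given type with bounded $\mu_{\max}$ form a bounded family. Harder--Narasimhan filtrations exist in families over a dense open subset of a reduced base. Finally, for $G$ locally free of rank $r$, the scheme $\Quot(G,l)$ of quotients of length $l$ is irreducible of dimension $(r+1)l$ (\cite{EL}, \cite[Theorem 6.A.1]{HL}).

\subsection{Counting sections}

We need the Le Potier--Simpson estimate in a form that is linear in the rank. Langer's version \cite{La1} has a logarithmic loss. An optimal version can be found in \cite[Section 3]{Fano}. The form below has a short proof by the classical device of taking determinants of jets, which is also used in \cite{DS}.

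\begin{lem}\label{sections}
Let $G$ and $G'$ be torsion-free sheaves on $X$.
\begin{enumerate}
\item $h^0(G)\le C\rk G\,\big(1+\mu_{\max}(G)_+\big)^2$.
\item $\hom(G,G')\le C\rk G\rk G'\,\big(1+(\mu_{\max}(G')-\mu_{\min}(G))_+\big)^2$.
\item If $G_1\subset G$ is the subsheaf generated by global sections, then
$$h^0(G)-h^0(G(-1))\le \deg G_1+\rk G_1\le\rk G\,\big(1+\mu_{\max}(G)_+\big).$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $G$ is locally free and that $N=h^0(G)>0$. Let $V=f_*G$, of rank $R=d\rk G$, and let $\mu=\mu_{\max}(V)\ge0$. The pull-back of the maximal destabilizing subsheaf of $V$ is $\mu$-semistable and maps non-trivially to $G$, so
\begin{equation}\label{push}
\mu_{\max}(f_*G)\le\mu_{\max}(G)/d .
\end{equation}
Let $\K_0=H^0(V)\otimes\OO_{\PP^2}$, and let $\K_t$ be the kernel of the map from $\K_0$ to the bundle of $(t-1)$-jets of $V$. Then $\K_t=0$ for $t\gg0$, and $\K_t/\K_{t+1}\subset V\otimes S^t\Omega_{\PP^2}$. Hence this factor has rank $n_t\le R(t+1)$ and degree at most $n_t(\mu-\frac32t)$. The degrees add up to zero, so $\sum tn_t\le\frac23\mu N$. The indices $t\le\frac43\mu$ therefore account for at least half of $N=\sum n_t$. Thus $N\le R(\frac43\mu+1)(\frac43\mu+2)$.

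(2) Apply (1) to $\mathcal{H}om(G,G')$.

(3) Let $F\in|H|$ be general. The left side is the dimension of the image of $H^0(G)$ in $H^0(G|_F)$. This image lies in $H^0(G_1|_F)$, and a globally generated bundle on a curve has at most $\deg+\rk$ independent sections.
\end{proof}

\subsection{Counting moduli}

For $w\ge0$, let $\M^w(v)$ be the stack of torsion-free sheaves of type $v$ and width at most $w$. It is of finite type and open in the stack of coherent sheaves. In particular $\M^0(v)$ is the stack of $\mu$-semistable sheaves. We write $\M^w(v)_\Lambda$ for the fibre of the determinant map over $\Lambda\in\Pic(X)$. The tensor product map $\M^w(v)_\Lambda\times\Pic^0(X)\to\M^w(v)$ is finite, \'etale and surjective, so local properties pass from one stack to the other.

Dimensions are those of stacks, so automorphisms count negatively. The dimension of a countable union of constructible sets is the supremum of their dimensions.

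\begin{defn}
The \emph{excess} of a family $Z$ of coherent sheaves with numerical class $v$ is $e(Z)=\dim Z+\chi(v,v)$.
\end{defn}

A versal deformation space of $E$ has embedding dimension $\ext^1(E,E)$, so
\begin{equation}\label{trivial}
e(Z)\le\max_{E\in Z}\ext^2(E,E).
\end{equation}
If $E$ is torsion-free, this space is cut out by at most $\ext^2(E,E)_0$ equations \cite[Section 4.5]{HL}. Hence every component of $\M^w(v)$ has excess at least $p_g$, and $\M^w(v)$ is a local complete intersection if equality holds for all components. At points with $\Ext^2(E,E)_0=0$ it is smooth of excess $p_g$.

\begin{lem}\label{filtered}
Let $Z_1,\dots,Z_s$ be families of sheaves with classes $v_1,\dots,v_s$. Suppose that $\ext^2(G_i,G_l)\le\epsilon_{il}$ for $l<i$, $G_i\in Z_i$ and $G_l\in Z_l$. Let $Z$ be the family of sheaves having an increasing filtration whose $i$-th factor lies in $Z_i$. Then
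$$e(Z)\le\sum_ie(Z_i)+\sum_{l<i}\big(\chi(v_l,v_i)+\epsilon_{il}\big).$$
\end{lem}

\begin{proof}
The stack of exact sequences $0\to E'\to E\to G\to0$ is representable over the stack of middle terms. Its fibre over a pair $(E',G)$ is $[\Ext^1(G,E')/\Hom(G,E')]$, of dimension $-\chi(G,E')+\ext^2(G,E')$. By induction on $s$,
$$\dim Z\le\sum_i\dim Z_i+\sum_{l<i}\big(-\chi(v_i,v_l)+\epsilon_{il}\big).$$
Now add $\chi(v,v)=\sum_{i,l}\chi(v_i,v_l)$.
\end{proof}

\begin{lem}\label{nonempty}
There is a constant $w_0$ such that $\M^{w_0}(v)_\Lambda\ne\emptyset$ whenever $\Delta\ge w_0$ and $c_1(\Lambda)=c_1$.
\end{lem}

\begin{proof}
Write $\nu$ in a basis of $\NS(X)$ modulo torsion, and round each coordinate up or down the appropriate number of times. This gives line bundles $L_1,\dots,L_r$ with $\bigotimes L_i=\Lambda$ and with $c_1(L_i)-\nu$ in a fixed compact set. The sum $\bigoplus L_i$ has bounded width and, by \eqref{additive}, bounded discriminant. Any larger $c_2$ is reached by multiplying $L_1$ by the ideal of a finite subscheme.
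\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Irreducibility results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Generic smoothness}

\begin{defn}
A torsion-free sheaf is \emph{$w$-decomposable} if it has a filtration with at least two factors, all non-zero, torsion-free and $\mu$-semistable, whose slopes lie in an interval of length $w$.
\end{defn}

A member of $\M^w(v)$ that is not $\mu$-stable is $w$-decomposable. The following statement is the heart of the paper. We take it for granted in this section and prove it in section \ref{sec key}.

\begin{lem}[Key lemma]\label{key}
Fix $j\ge0$. There are constants $w_*$, $r_*$ and $\Delta_*$ with the following property. Let $v$ be a type with $r\ge r_*$ and $\Delta\ge\Delta_*$. Let $Z\subset\M^0(v)$ be an irreducible locally closed substack with $e(Z)\ge-r^2$, whose members are locally free and satisfy $\Hom(E,E(j))_0\neq0$. Then the general member of $Z$ is $w_*$-decomposable.
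\end{lem}

For $j\ge j_0$, let $\B^w_j(v)\subset\M^w(v)$ be the closed subset of those sheaves that are not $\mu$-stable or have $\Hom(E,E(j))_0\ne0$. By Serre duality, $\Ext^2(E,E)_0=0$ outside $\B^w_j(v)$.

\begin{thm}\label{smooth}
Fix $w\ge0$, $j\ge j_0$ and $A\ge1$. There is a constant $\Delta_0>0$ such that, for every type $v$ of rank $r\ge2$,
\begin{equation}\label{bad}
e\big(\B^w_j(v)\big)\le\frac{r^2}{16}(\Delta_0-\Delta)_+-Ar .
\end{equation}
In particular, if $\Delta\ge\Delta_0$ then $\B^w_j(v)$ has codimension at least $Ar$ in every component of $\M^w(v)$.
\end{thm}

\begin{proof}
We may assume $w\ge w_*$. We argue by induction on $r$. Finitely many lower bounds will be imposed on $\Delta_0$, none of which depends on $r$. Note that \eqref{bad} implies
\begin{equation}\label{all}
e\big(\M^w(v)\big)\le p_g+\frac{r^2}{16}(\Delta_0-\Delta)_+ ,
\end{equation}
and that \eqref{all} also holds in rank one.

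By \eqref{trivial} and Lemma \ref{sections} we always have $e(\M^w(v))\le Cr^2$. This gives \eqref{bad} for $\Delta\le\Delta_0/2$, provided that $\Delta_0\ge32(C+A)$. Assume now that $\Delta>\Delta_0/2$. We bound three loci, which together cover $\B^w_j(v)$.

\vskip.05in
\emph{(a) The $w$-decomposable sheaves.} Fix the types $v_1,\dots,v_s$ of the factors; there are countably many choices. Put $x_i=r_i/r$, and let $x=x_m$ be the largest of these numbers. Set
$$u=\sum_{l<i}x_ix_l,\qquad b=\frac12\sum_{l<i}x_ix_l\|\nu_i-\nu_l\|^2,\qquad y=b+\sum_{i\ne m}x_i\Delta_i .$$
Then $u\le\frac12(1-x^2)\le1-x$ and $s\le2r^2u$. All the $\Delta_i$ are non-negative, and \eqref{additive} gives
\begin{equation}\label{xy}
\Delta\le x\Delta_m+y .
\end{equation}
By Serre duality and Lemma \ref{sections} we can apply Lemma \ref{filtered} with $\epsilon_{il}=Cr_ir_l$. Using \eqref{all} for the factors, together with \eqref{RR} and \eqref{hodge}, we find that the excess $e$ of our locus satisfies
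$$\frac e{r^2}\le\frac1{16}\sum_ix_i^2(\Delta_0-\Delta_i)_++Cu-\sum_ix_i(1-x_i)\Delta_i-\frac b2 .$$
We have $x_i\le\frac12$ for $i\ne m$. Hence, by \eqref{xy},
\begin{align*}
\sum_ix_i(1-x_i)\Delta_i+\frac b2&\ge(1-x)x\Delta_m+\frac y2\ge\frac{(1-x)\Delta}4+\frac y4,\\
\sum_ix_i^2(\Delta_0-\Delta_i)_+&\le x(\Delta_0-\Delta_m)_++(1-x)\Delta_0\\
&\le(\Delta_0-\Delta)_++y+(1-x)\Delta_0 .
\end{align*}
Since $\Delta>\Delta_0/2$, it follows that
$$\frac e{r^2}\le\frac1{16}(\Delta_0-\Delta)_+-(1-x)\Big(\frac{\Delta_0}{16}-C\Big).$$
As $(1-x)r\ge1$, this is the required bound if $\Delta_0\ge16(C+A)$.

\vskip.05in
\emph{(b) The $\mu$-stable locally free sheaves in $\B^w_j(v)$.} Let $Z$ be a component of this locus, and take $\Delta_0\ge2\Delta_*$. Suppose first that $r\ge\max(r_*,A)$. Either $e(Z)<-r^2\le-Ar$, or Lemma \ref{key} reduces us to case (a).

For the other ranks we use \cite[Theorem 0.1]{GL2}. It says that for fixed $r$, $\Lambda$, $j$ and $C_1$, and for $c_2\gg0$, the locus in $M(r,\Lambda,c_2)$ where $\Hom(E,E(j))_0\ne0$ has dimension at most the expected dimension minus $C_1$. In our notation this gives $e(Z)\le p_g-C_1$. Up to twists there are finitely many pairs $(r,\Lambda)$ with $r<\max(r_*,A)$, so a single large $\Delta_0$ serves for all of them.

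\vskip.05in
\emph{(c) The $\mu$-stable sheaves in $\B^w_j(v)$ that are not locally free.} Suppose that $E$ has colength $l\ge1$ in $E^{**}$. Then $E^{**}$ is $\mu$-stable of discriminant $\Delta-l/r$, and $\Hom(E^{**},E^{**}(j))_0\ne0$. The bound \eqref{bad} has already been proved for such locally free sheaves, whatever their discriminant. Passing from $E^{**}$ to $E$ adds at most $(r+1)l$ to the dimension and subtracts $2rl$ from $\chi(v,v)$. So the excess is at most
$$\frac{r^2}{16}(\Delta_0-\Delta)_+-Ar+\frac{rl}{16}-(r-1)l,$$
and the last two terms have negative sum.
\end{proof}

\begin{cor}\label{normal}
For each $w\ge0$ there is a constant $\Delta_0(w)$ with the following property. If $r\ge2$ and $\Delta\ge\Delta_0(w)$, then $\M^w(v)$ is a normal local complete intersection of pure excess $p_g$, and the $\mu$-stable bundles with $H^2(\End_0E)=0$ are dense in it. Likewise $\M^w(v)_\Lambda$ is normal, and these bundles are dense in it.
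\end{cor}

\begin{proof}
Apply Theorem \ref{smooth} with $j=j_0$ and $A=1$. Every component meets the complement of $\B^w_j(v)$, so it has excess $p_g$. The stack is thus a local complete intersection. It is smooth in codimension one, hence normal by Serre's criterion. By \eqref{all} and the count in (c), the sheaves of colength $l\ge1$ in their double dual have excess at most $p_g+rl/16-(r-1)l<p_g$.
\end{proof}

In this range connected components are irreducible, and $\M^w(v)_\Lambda$ is irreducible if and only if $\M^0(v)_\Lambda$ is.

\subsection{Lowering the discriminant}

Fix a smooth curve $\Gamma\in|nH|$ with $\Gamma^2>g(\Gamma)\ge2$; any sufficiently large $n$ will do. Put $w_1=2\,\Gamma\cdot H$, and fix $\Delta_1\ge\Delta_0(w_1)$ with $2\Delta_1>|\chi(\OO_X)|+g(\Gamma)$. The next proof follows \cite[Section 1]{OG1}. Corollary \ref{normal} lets us dispense with the stability of the modified sheaves.

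\begin{lem}\label{boundary}
If $r\ge2$ and $\Delta\ge\Delta_1$, then every component $\W$ of $\M^{w_1}(v)_\Lambda$ contains a sheaf that is not locally free.
\end{lem}

\begin{proof}
Suppose not. The Gieseker semistable members of $\W$ define an irreducible closed subvariety $W\subset M(r,\Lambda,c_2)$, which parametrizes only locally free sheaves. Its dimension is $2r^2\Delta-(r^2-1)\chi(\OO_X)$.

By \cite[Proposition 1.18]{OG1}, if all the members of such a variety restrict to stable bundles on $\Gamma$, then the theta divisor of the moduli space of bundles on $\Gamma$ pulls back to a class on $W$ with positive top self-intersection. This would force $\dim W\le(r^2-1)(g(\Gamma)-1)$, contrary to the choice of $\Delta_1$. So there are a $\mu$-semistable $E\in\W$ and an exact sequence of bundles on $\Gamma$
$$0\to S\to E|_\Gamma\to Q\to0,\qquad 0<p=\rk S<r,\qquad\mu(S)\ge\mu(Q).$$

Let $E'=\ker(E\to Q)$. There is an exact sequence $0\to Q(-\Gamma)\to E'|_\Gamma\to S\to0$. Let $Y$ be a component of the Quot scheme of $E'|_\Gamma$ through this point. Then
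$$\dim Y\ge\chi(Q(-\Gamma),S)\ge p(r-p)\big(\Gamma^2+1-g(\Gamma)\big)>p(r-p).$$

We claim that some quotient $S_y$, with $y\in Y$, has torsion. Otherwise, evaluation at a point $\gamma\in\Gamma$ maps $Y$ to a Grassmannian of dimension $p(r-p)$, so it contracts a complete curve $\Sigma$. The determinant of the universal quotient has degree zero on $\Sigma\times\{\gamma\}$, hence on every $\Sigma\times\{\gamma'\}$. Evaluation at every $\gamma'$ then contracts $\Sigma$, which is absurd.

The sheaves $E_y=\ker(E'\to S_y)\otimes\OO(\Gamma)$ form a flat family of determinant $\Lambda$ containing $E$. They satisfy $E(-\Gamma)\subset E_y\subset E(\Gamma)$, so they have width at most $w_1$ and belong to $\W$. If $S_y$ has torsion, then $E_y$ has finite non-zero colength in another torsion-free sheaf. So it is not locally free, a contradiction.
\end{proof}

\begin{lem}\label{descent}
If $r\ge2$ and $\Delta\ge\Delta_1$, then every component $\W$ of $\M^{w_1}(v)_\Lambda$ contains a sheaf $E$ with $\Delta(E^{**})<\Delta_1$.
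\end{lem}

\begin{proof}
Suppose not. Choose $E\in\W$ for which $G=E^{**}$ has the smallest discriminant, and let $l$ be the length of $G/E$. By Lemma \ref{boundary} there is a family $(G_t)$ over an irreducible curve, of width at most $w_1$ and determinant $\Lambda$, that contains $G$ and a sheaf $G'$ which is not locally free.

Choose $l$ distinct points of $X$ at which $G'$ is locally free, and shrink the curve so that all the $G_t$ are locally free there. The kernels of the surjections from the $G_t$ onto the structure sheaf of these $l$ points form an irreducible family. It meets $\W$, because $\Quot(G,l)$ is irreducible. So $\W$ contains a sheaf with double dual $G'^{**}$, and $\Delta(G'^{**})<\Delta(G)$. This contradicts the choice of $E$.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{main}
Let $(X,H)$ be a smooth complex polarized surface. There is a constant $\Delta_X$, depending only on $(X,H)$, such that for every $r\ge2$, every $\Lambda$, and every $c_2$ with $\Delta\ge\Delta_X$, the space $M(r,\Lambda,c_2)$ is non-empty, irreducible and normal, of dimension $2r^2\Delta-(r^2-1)\chi(\OO_X)$. The $\mu$-stable vector bundles with $H^2(\End_0E)=0$ form a dense open subset of it.
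\end{thm}

\begin{proof}
The Gieseker semistable sheaves form an open substack of $\M^0(v)_\Lambda$, and $M(r,\Lambda,c_2)$ is the good quotient of a smooth atlas of this substack. So everything except irreducibility follows from Lemma \ref{nonempty} and Corollary \ref{normal}.

We show by induction on $r$ that $\M^0(v)_\Lambda$ is irreducible for $\Delta\ge\Delta_X$. The lower bounds imposed on $\Delta_X$ will not depend on $r$. For $r=2$ the claim follows from Corollary \ref{normal} and the irreducibility of $M(2,\Lambda,c_2)$ for large $\Delta$ \cite[Theorem D]{OG1}. Let $r\ge3$, let $v$ be normalized, and let $\W$ and $\W'$ be components of $\M^{w_1}(v)_\Lambda$.

By Lemma \ref{descent}, $\W$ contains a sheaf whose double dual $G$ has $\Delta(G)<\Delta_1$. By \eqref{hilb} there is a constant $n_0$ such that $\chi(G(n_0))>0$ and $H^2(G(n_0))=0$. Hence $G(n_0)$ has a non-zero section. Let $L\subset G$ be the saturation of the corresponding subsheaf $\OO(-n_0)$. The line bundle $L(n_0)$ is effective of bounded degree, so $c_1(L)$ lies in a fixed finite set.

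The scheme $\Quot(G,l)$ is irreducible, so $\W$ contains all subsheaves of $G$ of the appropriate colength $l$. We can choose one, say $E$, that contains $L$. Then $Q=E/L\subset G/L$ is torsion-free. We have $\mu_{\min}(Q)\ge\mu_{\min}(G)$, and a subsheaf of $Q$ of rank $\rho$ has degree at most $(\rho+1)\mu_{\max}(G)-\mu(L)$. So the slopes of $Q$ are bounded by a constant. In the same way $\W'$ contains an extension $E'$ of a sheaf $Q'$ by a line bundle $L'$.

Let $v''$ be the type of rank $r-2$ obtained by subtracting the classes of $L$ and $L'$ from $v$. The classes $c_1(L)$, $c_1(L')$, $\nu(Q)$, $\nu(Q')$ and $\nu(v'')$ lie in a fixed compact set. By \eqref{additive}, each of
$$(r-1)\Delta(Q),\qquad(r-1)\Delta(Q'),\qquad(r-2)\Delta(v'')$$
is at least $r\Delta-C$. Taking $\Delta_X\ge C$, we see that $\Delta(Q)$, $\Delta(Q')$ and $\Delta(v'')$ are all at least $\Delta$. Lemma \ref{nonempty} then gives a sheaf $R$ of type $v''$, determinant $\Lambda\otimes(L\otimes L')^{-1}$ and width at most $w_0$.

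There is thus a constant $b\ge w_1$, independent of $\Delta_X$, such that the slopes of $L$, $L'$, $Q$, $Q'$ and $R$ lie in $[-b,b]$. Require $\Delta_X\ge\max(\Delta_0(2b),\Delta_0(6b))$. The sheaves $Q$ and $L'\oplus R$ have the same type and determinant, and width at most $2b$. The stack of all such sheaves is irreducible, by the inductive hypothesis and Corollary \ref{normal}. Its members have slopes in $[-3b,3b]$, so adding $L$ maps it into $\M^{6b}(v)_\Lambda$. The same applies to $Q'$ and $L\oplus R$. Scaling the extension classes of $E$ and $E'$ to zero, we find that
$$E,\qquad L\oplus Q,\qquad L\oplus L'\oplus R,\qquad L'\oplus Q',\qquad E'$$
all lie in one connected component of $\M^{6b}(v)_\Lambda$. This component is irreducible, because the stack is normal. It contains $\W$ and $\W'$ as open subsets, so $\W=\W'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
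\section{The key lemma}\label{sec key}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout this section $v$ is normalized, and $Z\subset\M^0(v)$ is a reduced irreducible locally closed substack of locally free sheaves, with $e(Z)\ge-r^2$. We replace $Z$ by a dense open substack whenever convenient; in particular $Z$ is smooth. For $E\in Z$ we write $\V=\End E$, a $\mu$-semistable bundle of degree zero. Finally we put
$$a=\big\lceil\sqrt{2\Delta/d}\,\big\rceil ,$$
which is roughly the twist at which $\chi(E(k))$ changes sign.

The proof of Lemma \ref{key} compares two estimates for $h^0(\V(2a+1))$, and has four steps.
\begin{enumerate}
\item A twisted endomorphism $\varphi$ of a general $E\in Z$ gives a lower bound for $h^0(\V(n))$, proportional to the rank of $\ad\varphi=[\varphi,-]$. This is Proposition \ref{commutator}.
\item For general $E\in Z$, the numbers $h^1(E(a))$ and $h^1(E^*(a))$ are small compared with $r\Delta$. This is Proposition \ref{BN}.
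\item These two numbers control $h^1(\V(2a+1))$, by Proposition \ref{tensor}. Riemann--Roch then gives an upper bound for $h^0(\V(2a+1))$.
\item Unless $E$ is decomposable, we can choose $\varphi$ with $\rk\ad\varphi\ge\frac23r^2$. The two bounds are then incompatible.
\end{enumerate}

\subsection{Commutators of twisted endomorphisms}

Let $T\subset H^1(\V)$ be the tangent space of $Z$ at $E$, that is, the image of the Kodaira--Spencer map of a smooth atlas. Since $\dim T=\dim Z+h^0(\V)$, Lemma \ref{sections} shows that its codimension is
\begin{equation}\label{kappa}
\kappa=h^2(\V)-e(Z)\le Cr^2 .
\end{equation}
Let $g$ denote the genus of a smooth curve in $|H|$.

\begin{lem}\label{curve}
For general $E\in Z$ and general $F\in|H|$ we have $h^0(\V|_F)\le Cr^2$.
\end{lem}

\begin{proof}
By semicontinuity it is enough to fix a smooth $F$ and take $E$ general. Let $r_i$ and $\mu_1>\mu_2>\cdots$ be the ranks and slopes of the Harder--Narasimhan factors of $E|_F$. Let $\V_+$ be the quotient of $\V|_F$ by the endomorphisms that preserve the filtration.

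The filtration deforms along $Z$, so $T$ maps to zero in $H^1(\V_+)$. The map $H^1(\V|_F)\to H^1(\V_+)$ is onto, and the cokernel of $H^1(\V)\to H^1(\V|_F)$ embeds in $H^2(\V(-1))$. Therefore
$$\sum_{l<i}r_ir_l(\mu_l-\mu_i+g-1)=-\chi(\V_+)\le h^1(\V_+)\le\kappa+h^2(\V(-1))\le Cr^2 .$$
The bundle $\V|_F$ is filtered by semistable bundles of rank $r_ir_l$ and slope $\mu_l-\mu_i$. Hence $h^0(\V|_F)\le\sum_{l\le i}r_ir_l(\mu_l-\mu_i+1)\le Cr^2$.
\end{proof}

\begin{prop}\label{commutator}
Let $i\ge0$, and let $E\in Z$ be general. For every $\varphi\in H^0(\V(i))$ and every $m\ge1$,
$$h^0(\V(m+i))\ge\frac d2\,m^2\rk(\ad\varphi)-C(i+1)r^2m ,$$
where $\rk(\ad\varphi)$ is the generic rank of $\ad\varphi:\V\to\V(i)$, and $C$ depends only on $(X,H)$.
\end{prop}

\begin{proof}
We may assume that $h^0(\V(i))$ is constant on $Z$. Then $\varphi$ extends over every first order deformation of $E$ inside $Z$. This means that $T$ lies in the kernel of $\ad\varphi:H^1(\V)\to H^1(\V(i))$.

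Let $N$ and $I$ be the kernel and the image of $\ad\varphi:\V\to\V(i)$. By semistability, $0\le\deg I\le idr^2$. Choose $F\in|H|$ general with respect to $E$ and $\varphi$, and let $D=mF$. Then $0\to N|_D\to\V|_D\to I|_D\to0$ is exact, and $I|_D\to\V(i)|_D$ is injective. The same holds on $F$.

Let $U\subset H^0(\V(m)|_D)$ be the preimage of $T$ under the connecting map of
$$0\to\V\to\V(m)\to\V(m)|_D\to0 .$$
It has codimension at most $\kappa$. Connecting maps commute with $\ad\varphi$. Hence $\ad\varphi(U)\subset H^0(\V(m+i)|_D)$ maps to zero in $H^1(\V(i))$, and its elements lift to $H^0(\V(m+i))$. Consequently
\begin{align*}
h^0(\V(m+i))&\ge\dim\ad\varphi\big(H^0(\V(m)|_D)\big)-\kappa\\
&\ge\chi(I(m)|_D)-h^1(N(m)|_D)-\kappa\\
&\ge\sum_{t=1}^m\big(\chi(I(t)|_F)-h^1(N(t)|_F)\big)-\kappa .
\end{align*}
Here $\chi(I(t)|_F)\ge td\rk I-gr^2$. Moreover, by Lemma \ref{curve},
$$h^1(N(t)|_F)\le h^1(N|_F)\le h^0(\V|_F)+\deg I+gr^2\le C(i+1)r^2 .$$
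Summing over $t$ and using \eqref{kappa} gives the result.
\end{proof}

\subsection{Approximate vanishing}

Fix a constant $k_0\ge1$ such that $H^1(\OO(k))=0$ for $k\ge k_0$.

\begin{lem}\label{quotients}
Let $k\ge k_0$ and $1\le\sigma\le r$. Let $\Q$ be the family of cokernels of injective maps $\OO(-k)^{\oplus\sigma}\to E$, with $E\in Z$. Then $e(\Q)\le C(r+\sigma k)^2$.
\end{lem}

\begin{proof}
A sheaf $Q\in\Q$ has homological dimension at most one, so its torsion subsheaf is zero or pure of dimension one. Take the Harder--Narasimhan filtration of the torsion subsheaf, for the slope $\chi/(c_1\cdot H)$. Follow it by the Harder--Narasimhan filtration of the torsion-free quotient, for $\mu$. We get $0=Q_0\subset\dots\subset Q_s=Q$, with semistable factors $G_i$.

Put $r_i=\rk G_i$, $d_i=c_1(G_i)\cdot H$, $t_i=r_i+|d_i|$ and $t=\sum t_i$. The torsion factors have $d_i>0$, and the others have slope at least $\mu(E)\ge-C$. Since $\sum d_i=r\mu(E)+\sigma kd$, we have $t\le C(r+\sigma k)$. By Lemma \ref{filtered} and \eqref{trivial}, applied to each of the countably many choices for the classes of the $G_i$, it suffices to prove the two claims below.

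\vskip.05in
\emph{Claim 1. For $l\le i$ we have $\ext^2(G_i,G_l)=\hom(G_l,G_i\otimes K)\le Ct_it_l$.}

If both factors are torsion-free, this follows from Lemma \ref{sections}. If only $G_l$ is a torsion sheaf, the group vanishes. Suppose that both are torsion sheaves. Then $G_i\otimes K$ embeds in $G_i(j_0)$, while $\Hom(G_l,G_i(-1))=0$ by semistability. For general $F\in|H|$, the sheaves $G_l|_F$ and $G_i|_F$ have lengths $d_l$ and $d_i$. So twisting $G_i$ by $\OO(1)$ raises the dimension of the $\Hom$ group by at most $d_id_l$. This gives the bound $(j_0+1)d_id_l$.

\vskip.05in
\emph{Claim 2. We have $\sum_i\chi(Q_{i-1},G_i)\le C(r+\sigma k)^2$.}

By Riemann--Roch, $\chi(Q_{i-1},G_i)$ equals
$$r_i\,\chi(Q_{i-1},\OO)-c_1(Q_{i-1})\cdot c_1(G_i)+\rk Q_{i-1}\,\big(\ch_2(G_i)-\tfrac12K\cdot c_1(G_i)\big).$$
We bound the sums over $i$ of the three terms separately.

For the first term, $\chi(Q_{i-1},\OO)\le\hom(Q_{i-1},\OO)+h^0(Q_{i-1}\otimes K)$. The first summand is at most $Cr$ by Lemma \ref{sections}. The second is at most $h^0(Q\otimes K)\le h^0(E\otimes K)\le Cr$, because $H^1(K(-k))=0$. The total contribution is at most $Cr^2$.

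The middle terms add up to $\frac12\big(\sum c_1(G_i)^2-c_1(Q)^2\big)$. By the Hodge index theorem $c_1(G_i)^2\le d_i^2/d$, and $c_1(Q)=r\nu+\sigma kH$ with $\nu\in\Pi$. So this sum is at most $C(r+\sigma k)^2$.

The last term vanishes when $G_i$ is a torsion sheaf, since then $\rk Q_{i-1}=0$. Otherwise let $\mu_i=\mu(G_i)$. By the Bogomolov inequality and \eqref{hodge}, the term is at most $C\rk Q_{i-1}\,r_i(1+\mu_i^2)$. Now $\rk Q_{i-1}\,|\mu_i|\le Ct$. Indeed, if $\mu_i\ge0$ then $\rk Q_{i-1}\,\mu_i\le\sum_{l<i}d_l$, and if $\mu_i<0$ then $|\mu_i|\le C$. So the term is at most $Ctt_i$, and the total is at most $Ct^2$.
\end{proof}

\begin{prop}\label{BN}
Let $\varepsilon>0$. If $r$ and $\Delta$ exceed a constant depending only on $\varepsilon$ and $(X,H)$, then a general $E\in Z$ satisfies
$$h^1(E(a))\le\varepsilon r\Delta,\qquad h^1(E^*(a))\le\varepsilon r\Delta .$$
\end{prop}

\begin{proof}
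The dual family satisfies the same hypotheses as $Z$, so it is enough to treat $E$. Let $\eta\in(0,\frac12)$ be a small number, to be chosen. The constants $C$ below do not depend on $\eta$, and we take $r$ and $\Delta$ large in terms of $\eta$. Put
$$k=\lfloor(1-\eta)a\rfloor,\qquad\sigma=\lceil\eta^2r\rceil\le2\eta^2r,\qquad S=\OO(-k)^{\oplus\sigma}.$$
By \eqref{hilb} we have $\chi(E(k))\le-\eta r\Delta$. We may assume that $h^0(E(k))$, and the rank $\rho$ of the subsheaf of $E(k)$ generated by its sections, are constant on $Z$.

We claim that $\rho<\sigma$ if $\eta$ is small. Suppose that $\rho\ge\sigma$. The stack of pairs consisting of $E\in Z$ and an injection $S\to E$ then has dimension $\dim Z+\sigma h^0(E(k))$. It maps to $\Q$, and the fibre over $Q$ has dimension at most $-\chi(Q,S)+\ext^2(Q,S)$. By Serre duality and Lemma \ref{sections}(3),
\begin{align*}
\ext^2(Q,S)=\sigma h^0(Q(k)\otimes K)&\le\sigma\big(h^0(E(k+j_0))+\sigma h^1(K)\big)\\
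&\le\sigma h^0(E(k))+C\sigma rk .
\end{align*}
Hence $\dim Z\le\dim\Q-\chi(Q,S)+C\sigma rk$. We add $\chi(E,E)=\chi(Q,Q)+\chi(Q,S)+\chi(S,E)$ and apply Lemma \ref{quotients}. The result is
$$-r^2\le e(Z)\le\sigma\chi(E(k))+C(r+\sigma k)^2\le-\eta^3r^2\Delta+Cr^2(1+\eta^4\Delta).$$
This is false if $C\eta<\frac12$ and $\Delta$ is large, which proves the claim.

Thus $\rho<\eta^2r$. Lemma \ref{sections}(1), applied to the subsheaf generated by sections, gives $h^0(E(k))\le C\eta^2r\Delta$. By Lemma \ref{sections}(3),
$$h^0(E(a))\le h^0(E(k))+C(a-k)ra\le C\eta r\Delta .$$
Finally, $h^2(E(a))=0$, and $\chi(E(a))\ge-Cra$ by \eqref{hilb}. So $h^1(E(a))\le C\eta r\Delta$, and it remains to choose $\eta$ with $C\eta\le\varepsilon$.
\end{proof}

\subsection{Cohomology of a tensor product}

On the plane, the tensor product of two regular bundles is regular. We need a version of this fact in which $H^1$ is small but not zero. It rests on the following analogue of the classical inequality $\dim BB'\ge\dim B+\dim B'-1$ for linear series.

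\begin{lem}\label{product}
Let $B$ and $B'$ be spaces of sections of vector bundles $V$ and $W$ on $\PP^1$, generating subsheaves of ranks $\rho$ and $\rho'$. Then the image $BB'$ of $B\otimes B'$ in $H^0(V\otimes W)$ satisfies
$$\dim BB'\ge\rho'\dim B+\rho\dim B'-\rho\rho' .$$
\end{lem}

\begin{proof}
Use a local coordinate $x$ and a local trivialization of $V$. For a point $y$, let $B_t(y)\subset B$ consist of the sections vanishing to order at least $t$ at $y$. Let $G_t\subset V_y$ be the space of their coefficients of $(x-y)^t$. Take $y$ general, so that the spaces $B_t(y)$ form vector bundles near $y$. If $s_y\in B_t(y)$ varies holomorphically, then $\partial_ys_y\in B_{t-1}(y)$, and its coefficient of $(x-y)^{t-1}$ is $-t$ times the coefficient of $(x-y)^t$ in $s_y$. Hence $G_0\supset G_1\supset\cdots$, and $\dim G_0=\rho$.

Choose a basis $e_1,\dots,e_\rho$ of $G_0$ and integers $\lambda_p\ge1$ such that $G_t$ is spanned by the $e_p$ with $\lambda_p>t$. Then $\sum\lambda_p=\dim B$. Define $e'_q$ and $\lambda'_q$ from $B'$ in the same way. The space $BB'$ contains a section with leading term $(x-y)^t\,e_p\otimes e'_q$ for every $p$, $q$ and $0\le t\le\lambda_p+\lambda'_q-2$. These $\sum_{p,q}(\lambda_p+\lambda'_q-1)$ sections are linearly independent.
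\end{proof}

\begin{lem}\label{plane}
Let $V$ and $W$ be vector bundles of rank $R$ on $\PP^2$, with slopes in $[-b,b]$. For every integer $n\ge3b$,
$$h^1(V\otimes W(2n+1))\le6R\,\big(h^1(V(n))+h^1(W(n))\big).$$
\end{lem}

\begin{proof}
Let $k>n$, and let $\ell$ be a general line. The image of $H^0(V(k))$ in $H^0(V(k)|_\ell)$ has dimension $\beta_V(k)=h^0(V(k))-h^0(V(k-1))$. The bound on the slopes gives $H^2(V(k-1))=H^2(V(k))=0$, so
$$\delta_V(k):=h^1(V(k-1))-h^1(V(k))=\chi(V(k)|_\ell)-\beta_V(k).$$
Let $V_1\subset V(k)$ be the subsheaf generated by sections, of rank $\rho_V(k)$. By Lemma \ref{sections}(3) on $\PP^2$, we have $\beta_V(k)\le\deg V_1+\rho_V(k)$. The quotient $V(k)/V_1$ has degree at least $(R-\rho_V(k))(k-b)$. It follows that
\begin{equation}\label{defect}
\beta_V(k)\le R(k+b+1),\qquad\delta_V(k)\ge(R-\rho_V(k))(k-b+1).
\end{equation}
The same holds for $W$.

Take $k,k'>n$ with $|k-k'|\le1$, and omit the argument $k$ for $V$ and $k'$ for $W$. The slopes of $V\otimes W$ lie in $[-2b,2b]$, so the formula for $\delta$ also applies to $V\otimes W$ at $k+k'$. We have
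$$\chi(V\otimes W(k+k')|_\ell)=R(\beta_V+\delta_V)+R(\beta_W+\delta_W)-R^2,$$
and Lemma \ref{product} gives $\beta_{V\otimes W}(k+k')\ge\rho_W\beta_V+\rho_V\beta_W-\rho_V\rho_W$. Subtracting,
$$\delta_{V\otimes W}(k+k')\le R(\delta_V+\delta_W)+(R-\rho_W)\beta_V+(R-\rho_V)\beta_W .$$
Since $k'\ge3b$, we have $k+b+1\le2(k'-b+1)$. So \eqref{defect} gives $(R-\rho_W)\beta_V\le2R\delta_W$, and symmetrically $(R-\rho_V)\beta_W\le2R\delta_V$. Therefore
$$\delta_{V\otimes W}(k+k')\le3R\big(\delta_V(k)+\delta_W(k')\big).$$
Sum this over all $m\ge2n+2$, with $k=\lfloor m/2\rfloor$ and $k'=\lceil m/2\rceil$. The numbers $\delta_V(k)$ and $\delta_W(k')$ are non-negative, and each occurs at most twice. By Serre vanishing the sums telescope to the stated inequality.
\end{proof}

\begin{prop}\label{tensor}
Let $E$ be a $\mu$-semistable bundle of normalized type. For every integer $n\ge C$,
$$h^1(\V(2n+1))\le Cr\,\big(h^1(E(n))+h^1(E^*(n))\big).$$
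\end{prop}

\begin{proof}
Let $V=f_*E$, $W=f_*E^*$ and $\mathcal A=f_*\OO_X$. For a bundle $G$ on $X$, duality gives $(f_*G)^*\simeq f_*(G^*\otimes K(3))$. Together with \eqref{push}, this shows that the slopes of $V$, $W$ and $\mathcal A$ lie in a fixed interval $[-b,b]$.

Since $f_*\V=V\otimes_{\mathcal A}W$, there is an exact sequence
$$V\otimes\mathcal A\otimes W\to V\otimes W\to f_*\V\to0 .$$
For $n\ge3b$ the first bundle, twisted by $2n+1$, has positive slopes and hence no $H^2$. The same is true of its image. So $H^1(V\otimes W(2n+1))\to H^1(\V(2n+1))$ is onto, and we apply Lemma \ref{plane} with $R=dr$.
\end{proof}

\subsection{Proof of the key lemma}

It remains to find a twisted endomorphism with small centralizer.

\begin{lem}\label{cases}
Let $E$ be a $\mu$-semistable bundle, let $i\ge0$, and let $\varphi\in H^0(\V(i))$ be non-zero and traceless. Then at least one of the following holds:
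\begin{enumerate}
\item $\rk(\ad\varphi)\ge\frac23r^2$;
\item $E$ is $6id$-decomposable;
\item $\rk(\ad\varphi)=\frac12r^2$ and $\tr\varphi^2\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
View $\varphi$ as a matrix over $\C(X)$. If all of its eigenspaces over the algebraic closure have dimension at most $r/3$, then by the Jordan normal form its centralizer has dimension at most $r^2/3$. This is case (1).

Otherwise some eigenvalue has an eigenspace of dimension greater than $r/3$. So do its conjugates, and hence its minimal polynomial $p$ has degree $\epsilon\le2$. The polynomial $p$ is a monic factor of the characteristic polynomial of $\varphi$. As $X$ is normal, its coefficients are regular sections of the appropriate powers of $\OO(i)$. We obtain a map $p(\varphi):E(-\epsilon i)\to E$, of rank less than $2r/3$.

Suppose that $p(\varphi)=0$. As $\varphi$ is not a scalar, $\epsilon=2$. Then $\varphi$ is semisimple, with two conjugate eigenvalues of multiplicity $r/2$ each. They are non-zero and opposite, because $\tr\varphi=0$. This is case (3).

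Suppose that $p(\varphi)\ne0$, and let $S\subset E$ be the saturation of its image. Write $\mu=\mu(E)$. Then $\mu_{\min}(S)\ge\mu-2id$. Since $\rk S<2\rk(E/S)$, we get $\mu(E/S)\le\mu+4id$. Let $Q$ be the last Harder--Narasimhan factor of $E/S$, so that $\mu\le\mu(Q)\le\mu+4id$. The kernel $S'$ of $E\to Q$ is an extension by $S$ of a sheaf whose slopes, if any, are at least $\mu$. So the slopes of $S'$ lie in $[\mu-2id,\mu]$. The Harder--Narasimhan filtration of $S'$, followed by $Q$, gives case (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
We may assume that $v$ is normalized and $Z$ is reduced. With $C$ as in Proposition \ref{commutator}, fix $m_1\ge1$ such that $\frac d4m_1^2-C(j+1)m_1\ge1$. Put $j'=j+m_1$ and $w_*=6j'd$. Take $r_*$ so large that
$$r_*^2>h^0(\OO(j'))+h^0(\OO(2j')).$$
Below we enlarge $r_*$ and choose $\Delta_*$, in terms of $j$ and $(X,H)$ only.

Let $E\in Z$ be general enough for Proposition \ref{commutator}, with $i=j$ and $i=j'$, and for Proposition \ref{BN}. Suppose that $E$ is not $w_*$-decomposable.

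We first find $i\in\{j,j'\}$ and $\varphi\in H^0(\V(i))$ with $\rk(\ad\varphi)\ge\frac23r^2$. Apply Lemma \ref{cases} to a non-zero traceless section of $\V(j)$. Case (2) is excluded, and in case (1) we are done. In case (3), Proposition \ref{commutator} with $m=m_1$ gives $h^0(\V(j'))\ge r^2$. The conditions $\tr\varphi=0$ and $\tr\varphi^2=0$ then amount to fewer homogeneous equations on $H^0(\V(j'))$ than there are unknowns. So they have a non-zero solution $\varphi$, and this $\varphi$ must fall under case (1).

Now let $n=2a+1$, so that $dn^2=8\Delta+O(\sqrt\Delta)$. Proposition \ref{commutator} with $m=n-i$ gives
\begin{equation}\label{lower}
h^0(\V(n))\ge\frac83\,r^2\Delta-Cr^2\sqrt\Delta .
\end{equation}
On the other hand, by \eqref{RR},
$$\chi(\V(n))=r^2\big(\tfrac d2n^2-2\Delta\big)+O(r^2n)=2r^2\Delta+O\big(r^2\sqrt\Delta\big).$$
Proposition \ref{tensor}, together with Proposition \ref{BN} for a sufficiently small fixed $\varepsilon$, gives $h^1(\V(n))\le\frac13r^2\Delta$ once $r_*$ and $\Delta_*$ are large. Hence
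$$h^0(\V(n))\le\chi(\V(n))+h^1(\V(n))\le\frac73\,r^2\Delta+Cr^2\sqrt\Delta .$$
For $\Delta_*$ large this contradicts \eqref{lower}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding remarks}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Two consequences}

Other asymptotic properties of the moduli space also become uniform in the rank. For fixed rank, the two below are contained in \cite{GL2} and \cite{OG1}.

\begin{cor}
Let $H'$ be a second polarization, and let $D\subset X$ be a smooth connected curve of genus at least two. There is a constant, depending only on $X$, $H$, $H'$ and $D$, such that the following hold for every $r\ge2$ when $\Delta$ exceeds it.
\begin{enumerate}
\item The moduli spaces $M(r,\Lambda,c_2)$ for $H$ and for $H'$ are birational.
\item A general member of $M(r,\Lambda,c_2)$ restricts to a stable bundle on $D$, and the restriction map to the moduli space of bundles on $D$ with determinant $\Lambda|_D$ is dominant.
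\end{enumerate}
\end{cor}

\begin{proof}
(1) The sheaf built in Lemma \ref{nonempty} has bounded width for both polarizations. So the two stacks of sheaves of bounded width meet. Both are open in the stack of all sheaves with the given invariants, and both are irreducible, with dense $\mu$-stable loci. Hence the general member of either one is $\mu$-stable for both polarizations.

(2) Apply Theorem \ref{smooth} with $j$ so large that $K^{-1}(j)\otimes\OO(-D)$ is effective. A general $E$ then has $H^2(\End_0E\otimes\OO(-D))=0$. So restriction to the stack of bundles on $D$ with determinant $\Lambda|_D$ is smooth at $E$. That stack is irreducible, and its stable locus is dense.
\end{proof}

\subsection{Further questions}

We have not computed $\Delta_X$, and our argument does not give its optimal value. In particular, O'Grady's question whether $\Delta>p_g+1$ suffices for generic smoothness, under his hypotheses on $X$ and $H$, is not decided here.

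Theorem \ref{smooth} shows that the obstructed locus has codimension at least $Ar$ for any prescribed $A$, once $\Delta$ is large. Part (a) of its proof suggests that the true order is $r\Delta$, uniformly in $r$.

Finally, characteristic zero is used in several places, notably in Lemmas \ref{sections} and \ref{product}. It would be interesting to know whether the results of \cite{La2} in positive characteristic can also be made independent of the rank.

\end{document}
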